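\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Rs}{\widehat{\mathbb{R}}^3}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\sm}{\setminus}
\newcommand{\ol}{\overline}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\res}{res}

\begin{document}

\title{A Wild Sphere All of Whose Homeomorphisms Extend}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Must a $2$-sphere in $\R^3$ be tame if each of its self-homeomorphisms extends to a homeomorphism of $\R^3$? We show that the answer is no, by constructing such a sphere which is not locally flat at any point. The example is obtained by inserting knot exteriors along an infinite link in a ball. The link is invariant under an action of a free group, up to components which can be removed by small homeomorphisms.
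\end{abstract}

\maketitle

\section{Introduction}

Write $\Rs=\R^3\cup\{\infty\}$ and let $\Sph^n$ be the unit sphere of $\R^{n+1}$. A topological $2$-sphere $\Sigma\subset\R^3$ is \emph{tame} if a homeomorphism of $\R^3$ carries it onto $\Sph^2$, and \emph{wild} otherwise. It is \emph{homogeneously embedded} if the homeomorphisms of the pair $(\R^3,\Sigma)$ act transitively on $\Sigma$. It is \emph{strongly homogeneously embedded} if every homeomorphism of $\Sigma$ onto itself extends to a homeomorphism of $\R^3$. Tame spheres have both properties. Whether such homogeneity forces tameness is a classical question; for its background see the surveys \cite{BC71,Bu75,Da78}. We will show that even strong homogeneity does not (Theorem~\ref{main}).

The earlier results on spheres point in the other direction. Burgess \cite{Bu77} proved that a sphere is tame from one side if it is locally tame modulo a tame $0$-dimensional set over which it is homogeneous. Answering a question from \cite{Da78}, Garza \cite{Ga79} proved that a sphere is tame if all of its isotopies extend to isotopies of $\R^3$. Our example shows that isotopies cannot be replaced by homeomorphisms in this statement. Wild examples are known in higher codimension. For homogeneous wild knots, including knots whose homeomorphisms extend, see Bothe \cite{Bo67} and Shilepsky \cite{Sh74}; for Cantor sets in high dimensions see Daverman \cite{Da79}. We know of no published example of a wild $2$-sphere in $\R^3$ which is even homogeneously embedded.

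The principal difficulty is that, by the open mapping theorem, small homeomorphisms of $\Sigma$ will have to have small extensions. It is therefore not enough to copy a wild point along an orbit of a dense countable group. A small extension must leave the large features of the embedding nearly in place, while it may distort the fine features arbitrarily.

We build the example from pieces called stitches. A stitch is a small handlebody in which a solid torus has been replaced by a knot exterior. Other stitches pass through its holes, and the replacement can be undone locally as soon as any one hole is empty. The stitches are arranged in layers which converge to a round sphere, and each layer consists of finitely many translates of one fine network under a free group. A generator of the group almost permutes these translates, and the stitches at which it fails to do so can be removed by a small homeomorphism. The untranslated networks form an infinite tower which can be unravelled only from the vicinity of one point. This tower makes the sphere wild.

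Several ingredients are borrowed. Hooked eyebolts were used by Bing \cite{Bi61}, and chains which unravel from one end by Fox and Artin \cite{FA48}. The curves inside our stitches are Milnor's Brunnian commutators \cite{Mi54}, and a surgery which is trivial when one hole is empty is familiar from the theory of claspers \cite{Ha00}. Section~\ref{Srec} is a shrinking argument in the manner of \cite{Bi52}, and the last step of the proof is the usual open mapping argument \cite{Pe50}.

All graphs, disks and handlebodies below are piecewise smooth. Distances are Euclidean unless we say otherwise. We use two standard facts freely (see \cite{He76}). A two-sided incompressible surface is $\pi_1$-injective, by the Loop Theorem. If a $3$-manifold is cut along a locally finite family of disjoint two-sided surfaces, each $\pi_1$-injective in the adjacent pieces, then each piece is $\pi_1$-injective in the manifold. A homeomorphism of a sphere centered at the origin is extended radially whenever it is applied to other points.

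\section{Preliminaries}

An \emph{eyebolt} is a circle, its \emph{ring}, with an arc, its \emph{stem}, attached by one end. Let $G\subset\R^3$ be the union of $m\ge2$ eyebolts which have only the free ends of their stems in common. Suppose that the rings bound disjoint disks whose interiors miss $G$. Let $H$ be a thin regular neighborhood of $G$, meeting each disk in a collar of its ring. We call $G$ the \emph{spine} of the handlebody $H$, and the parts of the disks outside $\Int H$ its \emph{caps}.

\begin{lem}\label{brunn}
There is a solid torus $T\subset\Int H$, with core $J$, such that:
\begin{enumerate}
\item if $D$ is a disk such that $D\cap H=\partial D$ is the boundary of a cap, then $J$ bounds a disk in every neighborhood of $H\cup D$;
\item $\partial H$ and $\partial T$ are incompressible in $H\sm\Int T$.
\end{enumerate}
\end{lem}

\begin{proof}
Identify $H$ with $\Pi\times[-1,2]$, where $\Pi$ is a disk with $m$ holes, so that the boundaries of the caps go around the holes. Let $y_1,\dots,y_m$ be the corresponding basis of $\pi_1(\Pi)$. Choose a loop $\gamma:[0,1]\to\Int\Pi$ representing
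\[
[\,\cdots[[y_1,y_2],y_3],\dots,y_m],
\]
which meets a closed collar of the outer boundary circle only in its base point. Let $J$ be the arc $\{(\gamma(t),t)\mid 0\le t\le1\}$, closed up by three sides of a vertical rectangle lying over this collar. Let $T$ be a tubular neighborhood of $J$.

If one hole of $\Pi$ is filled, then $\gamma$ becomes null-homotopic. The graphs of the loops of a null-homotopy give an isotopy of $J$ to the boundary of the rectangle. This proves (1).

The meridian of $T$ links $J$, and every other essential simple closed curve on $\partial T$ represents a non-zero power of $J$ in $\pi_1(H)$. So $\partial T$ is incompressible. Suppose that $\partial H$ has a compressing disk which misses $J$. Then a conjugate of $\gamma$ lies in a free factor $A$ of rank less than $m$. Its Magnus expansion is $1+\Theta+\cdots$, where
\[
\Theta=[\,\cdots[[Y_1,Y_2],Y_3],\dots,Y_m]\in(\Z^m)^{\otimes m}.
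\]
Applying a retraction onto $A$, we see that $\Theta\in H_1(A)^{\otimes m}$. Write $\Theta=\sum_jY_j\otimes\Theta_j$, and let $\ell$ be a non-zero linear functional on $\Z^m$ vanishing on $H_1(A)$. Then $\sum_j\ell(Y_j)\Theta_j=0$. But $\Theta_j$ is non-zero, and each of its monomials contains exactly the variables other than $Y_j$. Hence the $\Theta_j$ are linearly independent, a contradiction.
\end{proof}

Let $E$ be the exterior of a trefoil knot. To \emph{splice} along a solid torus $T\subset\R^3$ is to remove $\Int T$ and glue in $E$, so that the meridian and the preferred longitude of $T$ are matched with the preferred longitude and the meridian of $E$, respectively. Since $T$ is homotopy equivalent to a circle and the longitude of $E$ is null-homologous, the gluing map extends to a map $E\to T$. We call it the \emph{collapse}. It has degree $\pm1$, so it is onto.

\begin{defn}
A \emph{stitch} is a handlebody $H$ with caps, together with a solid torus $T$ as in Lemma~\ref{brunn}, a gluing map $\partial E\to\partial T$ and a collapse $E\to T$. A \emph{family} is a set of stitches with pairwise disjoint handlebodies, which lie in an open ball and are locally finite there.
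\end{defn}

We denote a stitch by its handlebody. For a finite family $L$, let $X(L)$ be the closed manifold obtained from $\Rs$ by splicing along the tori of $L$. For an infinite family let $X(L)$ be the inverse limit, under the collapses, of the manifolds of its finite subfamilies. It is a compact metrizable space. There are collapse maps $X(L)\to X(L')$ for $L'\subset L$, and in particular
\[
c_L:X(L)\to\Rs .
\]
This map is a homeomorphism over the complement of the solid tori, and we regard that complement as a subset of $X(L)$.

Next we describe how two stitches are hooked together. A \emph{box} is a smoothly embedded copy of $Q=[-3,3]^3$, with coordinates $(x,y,z)$. Its \emph{bottom face} is $z=-3$. The \emph{upper eyebolt} $Y^+$ has as its stem the polygonal arc with vertices
\[
(-2,0,3),\quad(-2,0,1),\quad(2,0,1),\quad(2,0,-1),
\]
and as its ring the boundary of $D^+=[-2,2]\times[-1,1]\times\{-1\}$. For $|t|\le1$, the \emph{lower eyebolt} $Y^-_t$ has as its stem the segment from $(t,0,-3)$ to $(t,0,0)$, and as its ring the boundary of $D^-_t=\{t\}\times[-1,1]\times[0,2]$. These eyebolts are pairwise disjoint, and so are these disks. The stem of $Y^+$ crosses each $D^-_t$ once, and the stem of each $Y^-_t$ crosses $D^+$ once. Put
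\[
\Lambda_Q=\bigcup_{|t|\le1}Y^-_t .
\]
This polyhedron misses $Y^+$ and collapses, in the piecewise linear sense, to the ring $\partial D_0^-$.

\begin{lem}\label{hook}
A simple closed curve on $\partial Q$ which separates $(-2,0,3)$ from $(0,0,-3)$ is not null-homotopic in $Q\sm(Y^+\cup Y^-_0)$.
\end{lem}

\begin{proof}
Let $K^+$ and $K^-$ be thin regular neighborhoods of $D^+$ and $D_0^-$. Delete from $Q$ a much thinner open neighborhood of the two eyebolts. What remains of $\partial K^\pm$ is a sphere with three holes, $P^\pm$.

Deleting the crossing stem from $K^\pm$ leaves a solid torus whose core is the ring. Hence what remains of $K^\pm$ is the product of an interval with a torus with one hole. In one end of this product, $P^\pm$ is the complement of a non-separating annulus. So $P^\pm$ is incompressible on the inside.

Outside $K^+\cup K^-$ the stems form four arcs, and each essential simple closed curve on $P^\pm$ is a meridian of one of them. Each of the four lies on an arc from $(-2,0,3)$ to $(0,0,-3)$ contained in the union of $K^+$, $K^-$ and the stems, and its meridian links that arc. So $P^\pm$ is incompressible on the outside as well. It follows that $P^-$ is $\pi_1$-injective in the complement of the eyebolts. The given curve is homotopic to a boundary curve of $P^-$.
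\end{proof}

\section{Unravelling stitches}

A stitch with an empty hole can be removed without changing anything far from it.

\begin{lem}\label{one}
Let $H$ be a stitch of a family $L$ and let $D$ be a cap of $H$. Let $N$ be an open neighborhood of $H\cup D$ which meets no other handlebody of $L$. Then there is a homeomorphism $X(L)\to X(L\sm\{H\})$ which is the identity outside $c_L^{-1}(N)$.
\end{lem}

\begin{proof}
By Lemma~\ref{brunn}(1), $T$ is an unknotted solid torus in the interior of a ball $K\subset N$. Then $K\sm\Int T$ is a solid torus with an open ball removed, and its meridian is the preferred longitude of $T$. This curve is glued to the meridian of $E$. Thus splicing turns $K$ into a $3$-sphere with an open ball removed, which is a ball. Extend the identity of $\partial K$ over it.
\end{proof}

\begin{defn}
Let $R$ be a subset of a family $L$. A \emph{chain in $R$} is a sequence $H_1,\dots,H_n$ of distinct members of $R$, with a cap $D_j$ of each $H_j$, such that the following holds. For $j<n$ the cap $D_j$ meets no handlebody of $L$ other than $H_j$ and $H_{j+1}$, and $D_n$ meets none other than $H_n$. The \emph{carrier} of the chain is $\bigcup_j(H_j\cup D_j)$.
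\end{defn}

The bound in the next lemma does not depend on the number of stitches removed.

\begin{lem}\label{unravel}
Suppose that $R\subset L$ is the union of finitely many chains in $R$. Let $N$ be an open neighborhood of their carriers, and let $F:N\to\R^4$ be a continuous map under which each carrier has image of diameter less than $\e$. Then there is a homeomorphism $h:X(L)\to X(L\sm R)$ which is the identity outside $c_L^{-1}(N)$ and satisfies
\[
|F\circ c_{L\sm R}\circ h-F\circ c_L|\le128\,\e\quad\text{on }c_L^{-1}(N).
\]
\end{lem}

\begin{proof}
Tile $\R^4$ by cubes of side $3\e$. Divide the cubes into $16$ classes, so that distinct cubes of one class are at least $3\e$ apart. Give each carrier an open neighborhood in $N$ whose image has diameter less than $\e$, and assign the chain to a cube which meets this image. For a cube $I$, let $O_I$ be the union of the neighborhoods of the chains assigned to $I$. Then $\diam F(O_I)\le8\e$, and the sets $O_I$ of one class are pairwise disjoint.

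Treat the classes one after another. For each chain assigned to a cube $I$ of the current class, remove those of its stitches which are still present, starting at the end of the chain. Lemma~\ref{one} applies to each removal, with support over $O_I$. All the removals for one class together change the value of $F$ by at most $8\e$.
\end{proof}

\section{Construction of the layers}\label{Scon}

We will choose radii $\frac12=r_0<r_1<\cdots$ with $r_k-r_{k-1}<2^{-k}$. Let $B_k$ be the closed ball of radius $r_k$ about the origin, $S_k=\partial B_k$, $A_k=B_k\sm\Int B_{k-1}$ and $B_{-1}=\emptyset$. Fix isotopies $\vp_k=(\vp_k^s)_{0\le s\le1}$ of $\Sph^2$, $k\ge2$, starting at the identity, such that every isotopy starting at the identity is the uniform limit of a subsequence. Put $\|\vp\|=\sup_{s,x}|\vp^s(x)-x|$.

Let $F_k$ be the free group on $a_1,\dots,a_k$, with identity $e$. Its elements are written as reduced words. For $u\in F_k$, let $\bar u\in F_{k-1}$ be obtained by setting $a_k=e$.

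After stage $k$ of the construction we will have homeomorphisms $g_1,\dots,g_k$ of $B_k$ which restrict to diffeomorphisms of each $A_j$. We let $F_k$ act on $B_k$ by $a_i\mapsto g_i$. We will also have a finite set $W_k\subset F_k$ containing $e$, and we put
\[
W_k^+=W_k\cup\{a_i^{\pm1}u\mid u\in W_k,\ i\le k\}.
\]
There will be finitely many stitches $H_v$, $v\in V_k$. The stitches $u(H_v)$ with $u\in W_k$ are the \emph{stitches of stage $k$}, and some of them will form a family $L_k$. Put
\[
M_k=X(L_1\cup\dots\cup L_k).
\]
Finally, there will be a finite set of at least two \emph{outer boxes}, a homeomorphism $f_k:M_k\to\Sph^3$ and a number $\eta_{k+1}>0$. The point $(0,0,-3)$ of an outer box $Q$ is its \emph{port} $p_Q$. The following conditions will hold.

\begin{itemize}
\item[(C1)] The handlebodies of stage $k$ lie in $\Int B_k\sm B_{k-2}$. All handlebodies of stages at most $k$ are pairwise disjoint, and so are all their caps.
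\item[(C2)] Each outer box $Q$ lies in $A_k\sm S_{k-1}$ and meets $S_k$ in its bottom face. Its upper eyebolt is part of the spine of a stitch $H_{v(Q)}$ which misses $\Lambda_Q$. Distinct outer boxes give distinct $v(Q)$.
\item[(C3)] The sets $w(Q)$, for $w\in W_k^+$ and $Q$ an outer box, are pairwise disjoint and have diameter less than $2^{-k}$. The set $w(Q)$ meets no handlebody or cap of stage at most $k$, except those of $w(H_{v(Q)})$ when $w\in W_k$.
\item[(C4)] For each $w\in W_k^+$, every point of $S_k$ is at distance less than $2^{-k}$ from some $w(p_Q)$.
\item[(C5)] $\diam f_k(w(\Lambda_Q))<\eta_{k+1}$ for all $w\in W_k^+$ and all outer boxes $Q$.
\end{itemize}

To start, let $f_0:\Rs\to\Sph^3$ be inverse stereographic projection and let $\eta_1=3$. At stage $1$, Steps 1--3 below are replaced by the following choices: $r_1=\frac34$, $g_1$ is the reflection of $B_1$ in a plane through the origin, $W_1=\{e\}$ and $N=0$. There are no earlier ports at stage $1$.

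In Steps 1--3 we have $k\ge2$, and $Q$ ranges over the outer boxes of stage $k-1$.

\smallskip\noindent\emph{Step 1. The set $W_k$.}
Choose an integer $N$ and a path $\alpha:[0,N]\to S_{k-1}$ which starts at the north pole, visits every port at an integer time, and satisfies
\begin{equation}\label{alpha}
\diam w(\alpha[n-1,n])<2^{-k}\qquad(1\le n\le N,\ w\in W_{k-1}^+).
\end{equation}
Let $n(u)$ be the number of letters $a_k^{\pm1}$ in $u\in F_k$. Let $W_k$ consist of the words $u$ such that $n(u)\le N$ and $\ol{u'}\in W_{k-1}^+$ for every terminal subword $u'$ of $u$, including $u$ itself. This set contains the terminal subwords of its members. It is finite, because each subword of a member which is free of $a_k^{\pm1}$ lies in $W_{k-1}^+(W_{k-1}^+)^{-1}$.

\smallskip\noindent\emph{Step 2. The new generator on $B_{k-1}$.}
Free groups admit left-invariant linear orders \cite{CR16}; fix one on $F_k$. Put $\kappa(u)=\bar u^{-1}u$. Then
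\[
\kappa(a_iu)=\kappa(u)\quad(i<k),\qquad
\kappa(a_ku)=(\bar u^{-1}a_k\bar u)\,\kappa(u).
\]
Let $\sigma>0$ be small. Embed the finite ordered set $\kappa(W_k)$ increasingly in $(-\sigma,\sigma)$, sending $e$ to $0$, and let $t(u)$ be the image of $\kappa(u)$. For fixed $w\in W_{k-1}^+$, the partial map
\[
t(u)\longmapsto t(a_ku)\qquad(\bar u=w;\ \ u,\,a_ku\in W_k)
\]
is well defined and increasing. Extend it to a diffeomorphism $\lambda_w$ of $\R$ supported in $(-\sigma,\sigma)$. On each $Q$ put
\[
\tau_w(x,y,z)=\bigl(x+\chi(y,z)(\lambda_w(x)-x),\,y,\,z\bigr).
\]
Here $\chi$ is smooth, has values in $[0,1]$, equals $1$ near the projection of $Y_0^-$ to the $(y,z)$-plane, and is supported close to this projection. For small $\sigma$ the diffeomorphism $\tau_w$ is the identity on $H_{v(Q)}\cap Q$ and near all faces except the bottom one.

Define $g_k=w\circ\tau_w\circ w^{-1}$ on each $w(Q)$, and let $g_k$ be the identity on the rest of $B_{k-1}$. By (C2) and (C3),
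\begin{equation}\label{fixold}
g_k\text{ is the identity on }B_{k-2}\text{ and on all handlebodies of stage}<k.
\end{equation}
Induction on the length of $u$ shows that, in the coordinates of $Q$,
\begin{equation}\label{slices}
u(Y_0^-)=\bar u(Y^-_{t(u)})\qquad(u\in W_k),
\end{equation}
and that near $Y_0^-$ the map $\bar u^{-1}u$ has the form $(x,y,z)\mapsto(\lambda(x),y,z)$. Since $\bar u$ and $t(u)$ determine $u$, the eyebolts \eqref{slices} are pairwise disjoint. The set $W_k$ was chosen before $\sigma$. Hence we may take $\sigma$ so small that on $B_{k-1}$
\begin{equation}\label{near}
|g_k-\mathrm{id}|<2^{-k}\quad\text{and}\quad|u-\bar u|<2^{-k}\quad(u\in W_k).
\end{equation}

\smallskip\noindent\emph{Step 3. The generators on $A_k$.}
Choose $r_k<r_{k-1}+2^{-k}$ so close to $r_{k-1}$ that $f_{k-1}$ maps each radial segment of $A_k$ to a set of diameter less than $\eta_k$. Let $\rho_i$ be the radial extension of $g_i|S_{k-1}$. Let $s:[r_{k-1},r_k]\to[0,1]$ be continuous, zero near $r_{k-1}$, and equal to $1$ at $r_k$. Extend $g_1,\dots,g_k$ by diffeomorphisms of $A_k$ such that on $A_k$
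\begin{equation}\label{ext}
|g_i^{\pm1}-\rho_i^{\pm1}|<2^{-k}\quad(i<k),\qquad
|g_k(x)-\rho_k(\vp_k^{s(|x|)}(x))|<2^{-k}.
\end{equation}
For $g_k$ we use the approximation theorem of Moise and Munkres \cite{Mo77,Mu60}: a homeomorphism of a compact smooth $3$-manifold, which is a diffeomorphism near one boundary component, is a uniform limit of diffeomorphisms agreeing with it on that component.

\smallskip\noindent\emph{Step 4. The graph.}
Take a fine triangulation of a concentric shell in $\Int A_k$ which fills nearly all of $A_k$. Let $V_k$ be its vertex set. Join the ports of stage $k-1$ by disjoint short arcs to distinct vertices on the inner boundary of the shell, called \emph{entry vertices}. Call the vertices on the outer boundary \emph{exit vertices}, and join each of them radially to $S_k$. The added arcs are \emph{legs}. Let $P_k$ be the union of the $1$-skeleton and the legs. As the mesh tends to zero, all paths in $A_k$ are followed arbitrarily closely by edge paths.

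For $0\le n\le N$ choose a vertex $z_n$ close to $\alpha(n)$, taking the corresponding entry vertex if $\alpha(n)$ is a port. If $k=1$, choose $z_0$ close to the north pole of $S_0$. We call $z_0$ the \emph{seed} of stage $k$. Put $Z_0=\{z_0\}$. For $1\le n\le N$, obtain $Z_n$ from $Z_{n-1}$ by adding the vertices of an edge path from $z_{n-1}$ to $z_n$ close to $\alpha[n-1,n]$. Put $Z_{N+1}=V_k$.

If these choices are fine enough, then the following hold for all $u\in W_k$.
\begin{itemize}
\item[(P1)] Each vertex is joined to an exit vertex by an edge path $\pi$ with $\diam f_{k-1}(u(\pi))<\eta_k$.
\item[(P2)] If $k\ge2$, each vertex is joined to an entry vertex by an edge path $\pi$ with $\diam u(\pi)<4\cdot2^{-k}$.
\item[(P3)] For $1\le n\le N+1$, each vertex of $Z_n$ is joined to $Z_{n-1}$ by an edge path $\pi$ with vertices in $Z_n$ and $\diam u(\pi)<4\cdot2^{-k}$.
\end{itemize}
For (P1), take the radial segment from $u(v)$ to $S_k$, pull it back by $u$, and follow the result by an edge path. For (P2), do the same with a path which goes radially from $u(v)$ to $S_{k-1}$, and then along a shortest arc to the nearest point $u(p_Q)$. It has diameter less than $4\cdot2^{-k}$ by (C4) and \eqref{near}. For $n\le N$, (P3) follows from \eqref{alpha} and \eqref{near}. For $n=N+1$ it follows from (P2), because $Z_N$ contains the entry vertices, or from $\diam A_1<2$ if $k=1$.

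We require in addition that $V_k$ be $2^{-k}$-dense in $A_k$, that the seed be within $2^{-k}$ of the north pole of $S_{k-1}$, and that the following hold for all $u\in W_k^+$.
\begin{itemize}
\item[(P4)] Each point of $S_k$ is at distance less than $2^{-k}$ from $u(P_k\cap S_k)$. For each edge or leg $\beta$ we have $\diam u(\beta)<2^{-k}/10$ and $\diam f_{k-1}(u(\beta))<\eta_k/10$.
\end{itemize}

\smallskip\noindent\emph{Step 5. General position.}
Put $P(u)=u(P_k)$ for $u\in W_k$, and $P(u)=u(P_k\cap S_k)$ for $u\in W_k^+\sm W_k$. We claim that an arbitrarily small change of the generators on $A_k\sm S_{k-1}$ makes these sets pairwise disjoint.

List $W_k$ in order of length, followed by $W_k^+\sm W_k$. Suppose that the sets preceding $P(u)$ are pairwise disjoint. Write $u=au'$, where $a$ is a letter and $u'\in W_k$ precedes $u$. Replace the homeomorphism $a$ by $a\circ\theta$, and $a^{-1}$ accordingly. Here $\theta$ is a small diffeomorphism of $A_k$ which fixes $S_{k-1}$ and is supported in a neighborhood of $P(u')$ missing the other preceding sets. No preceding set changes. Indeed, each of them is obtained by applying letters which carry one preceding set into another, and neither the step from $u'$ to $au'$ nor its reverse has occurred yet. By \eqref{slices}, $P(u)$ misses the preceding sets on $S_{k-1}$. All these sets are graphs which meet $S_k$ in finite sets. So a generic $\theta$ makes $P(u)$ disjoint from the preceding sets, and the claim follows.

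We make the change so small that \eqref{ext} and (P1)--(P4) remain true.

\smallskip\noindent\emph{Step 6. The stitches.}
Place a small box around the midpoint of each edge of the triangulation. Place a small box in $A_k$ at each point of $P_k\cap S_k$, with its bottom face in $S_k$ and with that point as its port. The latter are the outer boxes of stage $k$. Each box is to meet $P_k$ in one arc from $(-2,0,3)$ to $(0,0,-3)$.

Delete these arcs from $P_k$. Insert $Y^+$ and $Y_0^-$ in each box on an edge, insert $Y^+$ in each outer box of stage $k$, and insert $Y_0^-$ in each outer box of stage $k-1$. The result is a disjoint union of spines $G_v$, one for each $v\in V_k$. By Step~5 and \eqref{slices}, if the boxes are small, then the graphs $u(G_v)$, $u\in W_k$, are pairwise disjoint and miss all earlier handlebodies. The images of the new boxes under $W_k$, and of the new outer boxes under $W_k^+$, are then pairwise disjoint too, and the image of such a box under $u$ misses $u'(G_v)$ for $u'\in W_k\sm\{u\}$.

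Let $H_v$ be a thin regular neighborhood of $G_v$ which meets the boundary of each box it enters in one disk. Make it a stitch. For $u\in W_k$, transport the torus, the gluing map, the collapse and the caps by $u$, with one exception. If $v$ is an entry vertex, its cap in the old outer box is called its \emph{entry cap}. As the entry cap of $u(H_v)$ we take the part of $\bar u(D^-_{t(u)})$ outside $\Int u(H_v)$. By the remark following \eqref{slices}, this disk has the same boundary as the transported cap, so Lemma~\ref{brunn}(1) applies to it.

For small boxes and thin handlebodies, (C1)--(C4) hold. Moreover, a cap of $u(H_v)$ meets at most one other handlebody of stage at most $k$:
\begin{itemize}
\item[(H1)] the cap on an edge $vv'$ meets $u(H_{v'})$;
\item[(H2)] the entry cap in $\bar u(Q)$ meets $\bar u(H_{v(Q)})$ if $\bar u\in W_{k-1}$, and none otherwise;
\item[(H3)] the cap in a new outer box meets none.
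\end{itemize}
Later handlebodies meet $B_k$ only in the sets $w(Q)$ of (C3). So they never meet the caps in (H1) and (H2).

Let $H_v^*$ be the union of $H_v\cap A_k$ and the new boxes which $H_v$ enters. By (P4) we may also arrange that
\begin{equation}\label{star}
\diam u(H_v^*)<2^{-k},\qquad\diam f_{k-1}(u(H_v^*))<\eta_k\qquad(u\in W_k^+).
\end{equation}
For $u\in W_k$, the rest of $u(H_v)$ lies in an old box $\bar u(Q)$, as close as we wish to $\bar u(\Lambda_Q)$. By (C3) and (C5) of stage $k-1$, we obtain:
\begin{itemize}
\item[(H4)] $u(H_v)$ and its caps lie within $3\cdot2^{-k}$ of $u(v)$;
\item[(H5)] $f_{k-1}$ maps $u(H_v)$ and its caps, other than the entry cap, to within $2\eta_k$ of $f_{k-1}(u(v))$.
\end{itemize}
Now define
\[
L_k=\{u(H_v)\mid u\in W_k,\ v\in V_k\sm Z_{n(u)}\},
\]
where $n(e)=0$ also for $k=1$. Stage $k$ is completed by Lemma~\ref{shrink}, which provides $f_k$ and $\eta_{k+1}$.

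\section{Recognizing the $3$-sphere}\label{Srec}

Let $b_k:M_k\to M_{k-1}$ and $c_k:M_k\to\Rs$ be the collapse maps. Let $d$ be the chordal metric on $\Rs$, normalized so that $d(x,y)\le|x-y|$.

\begin{lem}\label{shrink}
There are a homeomorphism $f_k:M_k\to\Sph^3$ and a number $0<\eta_{k+1}\le\eta_k/2$ such that \textup{(C5)} holds and:
\begin{enumerate}
\item $|f_k-f_{k-1}\circ b_k|\le641\,\eta_k$, and $f_k=f_{k-1}\circ b_k$ on $c_k^{-1}(B_{k-2})$;
\item $|f_k(x)-f_k(y)|\ge3000\,\eta_{k+1}$ whenever $d(c_k(x),c_k(y))\ge3\cdot2^{-k}$.
\end{enumerate}
\end{lem}

\begin{proof}
We work in the family $L_1\cup\dots\cup L_k$. Let $u(H_v)\in L_k$. Follow a simple edge path from $v$ as in (P1), stopping just before the first vertex of $Z_{n(u)}$ if there is one. By (H1) and (H3), the corresponding stitches form a chain in $L_k$. By (H5), $f_{k-1}$ maps its carrier to a set of diameter less than $5\eta_k$. Lemma~\ref{unravel}, with $F=f_{k-1}$, gives a homeomorphism $h:M_k\to M_{k-1}$ which is the identity over $B_{k-2}$ and satisfies
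\[
|f_{k-1}\circ h-f_{k-1}\circ b_k|\le640\,\eta_k .
\]
By compactness we can choose $\eta_{k+1}\le\eta_k/2$ so that
\begin{equation}\label{sep}
|f_{k-1}h(x)-f_{k-1}h(y)|\ge3000\,\eta_{k+1}\quad\text{if }d(c_k(x),c_k(y))\ge2^{-k}.
\end{equation}

For each outer box $Q$ of stage $k$, consider the set $w(H_{v(Q)}\cup Q)$ if $w\in W_k$, and the set $w(Q)$ if $w\in W_k^+\sm W_k$. These compact sets are pairwise disjoint. Exit vertices are not entry vertices, so \eqref{star} applies to them. Choose pairwise disjoint open neighborhoods $O=O(w,Q)$ in $\R^3\sm B_{k-1}$, meeting no further handlebodies of stage at most $k$, with $\diam O<2^{-k}$ and $\diam f_{k-1}(O)<\eta_k$.

The ring $w(\partial D_0^-)$ bounds a disk in $O$. It also bounds a disk in $c_k^{-1}(O)$. This is clear if $O$ contains no stitch of $L_k$. Otherwise apply Lemma~\ref{one} to $w(H_{v(Q)})$ and its cap in $w(D^+)$. We obtain a homeomorphism $c_k^{-1}(O)\to O$ which is the identity near the ring.

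It follows that the ring lies in the interior of a ball in $c_k^{-1}(O)$. A regular neighborhood of $w(\Lambda_Q)$ is also a regular neighborhood of the ring. Hence a homeomorphism supported in $c_k^{-1}(O)$ moves $w(\Lambda_Q)$ into this ball, where it can be shrunk to arbitrarily small size. Doing this in every $O$, we get a homeomorphism $\psi$ of $M_k$ such that $f_k=f_{k-1}\circ h\circ\psi$ satisfies (C5). The map $\psi$ changes $f_{k-1}\circ b_k$ by less than $\eta_k$, which gives (1). It changes $c_k$ by less than $2^{-k}$, so (2) follows from \eqref{sep}.
\end{proof}

The induction is now complete. Let $B$ be the closure of $\bigcup B_k$, and put
\[
\Sigma=\partial B,\qquad L=\bigcup_kL_k,\qquad X=X(L),\qquad c=c_L .
\]
By (C1), $L$ is locally finite in $\Int B$. So $\Sigma$ is a subset of $X$, and it bounds the closed $3$-cell $\Rs\sm\Int B\subset X$. The rest of $X$ is the $3$-manifold $U=c^{-1}(\Int B)$. Put $C=U\cup\Sigma$.

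\begin{thm}\label{sphere}
The space $X$ is homeomorphic to $\Sph^3$.
\end{thm}

\begin{proof}
Let $\Phi_k:X\to\Sph^3$ be the collapse onto $M_k$ followed by $f_k$. By Lemma~\ref{shrink}(1), these surjections converge uniformly to a surjection $\Phi$, and $|\Phi-\Phi_k|\le1282\,\eta_{k+1}$. It suffices to show that $\Phi$ is one-to-one.

Let $x\ne y$. If $c(x)\ne c(y)$, then Lemma~\ref{shrink}(2) gives, for large $k$,
\[
|\Phi(x)-\Phi(y)|\ge(3000-2\cdot1282)\,\eta_{k+1}>0 .
\]
If $c(x)=c(y)$, then this point lies in some $B_j$. On $c^{-1}(B_j)$ we have $\Phi=\Phi_{j+1}$. This map is one-to-one there, because the stitches of stage greater than $j+1$ miss $B_j$.
\end{proof}

\section{Existence of small essential loops}

To prove that $\Sigma$ is wild we need only the untranslated stitches $H_v$, where $v\in V=\bigcup V_k$. The set $\Gamma=\bigcup P_k$ is a graph with vertex set $V$, in which two legs meeting at a port count as one edge. Each edge $vv'$ passes through exactly one box, and in this box the spines $G_v$ and $G_{v'}$ form the pair $Y^+\cup Y_0^-$.

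The $1$-skeleton of a triangulated connected $3$-manifold has no cut vertex, and consecutive skeleta are joined in $\Gamma$ by at least two disjoint edges. Hence $\Gamma$ has no cut vertex, and any two edges at a vertex lie on a common cycle.

\begin{lem}\label{incomp}
Each surface $\partial H_v$ is incompressible in the manifold $\Omega=\Int B\sm\bigcup_{v'\in V}\Int H_{v'}$.
\end{lem}

\begin{proof}
For each box $Q$, the set $\partial Q\cap\Omega$ is an annulus whose boundary circles lie on two different handlebodies. It is incompressible inside $Q$ by Lemma~\ref{hook}. It is incompressible outside the boxes because its core links a cycle of $\Gamma$. So these annuli are incompressible in $\Omega$.

Suppose that $\partial H_v$ has a compressing disk $\Delta$. Choose it transverse to the annuli, with the least number of components of intersection. A circle of intersection bounds a disk in its annulus, and surgery along an innermost such disk would reduce this number. An arc of intersection has both ends on the same boundary circle of its annulus, so it cuts off a disk. Surgery along an outermost such disk gives two disks with fewer intersections, and one of them is again a compressing disk. Therefore $\Delta$ misses the annuli.

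If $\Delta$ lies in a box $Q$, it compresses the torus with one hole $\partial H_v\cap Q$. The boundary of this surface is then null-homotopic in $Q\cap\Omega$, contrary to Lemma~\ref{hook}.

Otherwise $\partial\Delta$ lies in the part of $\partial H_v$ outside the boxes. This is a sphere with one hole for each edge at $v$, and $\partial\Delta$ divides the holes into two non-empty sets. A cycle of $\Gamma$ which contains one edge from each set has linking number $\pm1$ with $\partial\Delta$. But the cycle lies in the union of the boxes and the interiors of the handlebodies, so it misses $\Delta$. This is a contradiction.
\end{proof}

\begin{thm}\label{wild}
The sphere $\Sigma$ is not locally flat in $X$ at any point other than, possibly, its north pole.
\end{thm}

\begin{proof}
Let $L^e\subset L$ consist of the stitches $H_v$ for which $v$ is not a seed. Let $\Omega'$ be obtained from $\Int B$ by splicing along $L^e$ and deleting the interiors of the handlebodies of the seeds. It is the union of $\Omega$, the manifolds $H_v\sm\Int T_v$ and the trefoil exteriors $E_v$, for $H_v\in L^e$. By Lemmas~\ref{brunn}(2) and~\ref{incomp}, these pieces are glued along incompressible surfaces. Hence $\pi_1(E_v)\to\pi_1(\Omega')$ is injective.

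Let $p\in\Sigma$ be different from the north pole. The handlebodies of the seeds converge to the north pole, so every sufficiently small neighborhood $O$ of $p$ in $X$ misses them. The collapse $X\to X(L^e)$ then maps $O\cap U$ into $\Omega'$, and it is the identity on each $E_v$. Since $c^{-1}(p)=\{p\}$, the set $O$ contains the preimage of a neighborhood of $p$ in $\R^3$. By (H4) and the density of $V_k$, it contains some $E_v$. An essential loop of $E_v$ is not null-homotopic in $O\cap U$.

If $\Sigma$ were locally flat at $p$, there would be arbitrarily small $O$ for which $O\cap U$ is an open half-space.
\end{proof}

\section{Extending homeomorphisms over $\R^3$}

We first extend a countable set of homeomorphisms. Fix $i$. By \eqref{ext}, the radial extensions of $g_i^{\pm1}|S_k$ converge uniformly on $B$ as $k\to\infty$, with successive differences $O(2^{-k})$. Hence $g_i$ extends to a homeomorphism of $B$. By \eqref{near} and \eqref{ext}, for $i\ge2$,
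\begin{equation}\label{gsize}
\sup_B|g_i-\mathrm{id}|\le2\|\vp_i\|+O(2^{-i}),\qquad
\sup_\Sigma|g_i-\vp_i^1|=O(2^{-i}).
\end{equation}
All implied constants are absolute. The homeomorphism $g_1|\Sigma$ reverses orientation.

\begin{lem}\label{lift}
For each $i$ there is a homeomorphism $\hat g_i$ of $C$ which agrees with $g_i$ on $\Sigma$, is the identity on $c^{-1}(B_{i-2})$, and satisfies
\[
|c\circ\hat g_i-c|\le\sup_B|g_i-\mathrm{id}|+2560\cdot2^{-i}.
\]
\end{lem}

\begin{proof}
Let $a$ be $a_i$ or $a_i^{-1}$. Let $L^a\subset L$ consist of all stitches of $L$ of stage less than $i$, and of those $u(H_v)\in L_k$, $k\ge i$, for which $au\in W_k$ and $(au)(H_v)\in L_k$. We claim that each stitch $u(H_v)\in L_k\sm L^a$ lies in a chain in $L_k\sm L^a$, all of whose members belong to the same word $u$, and whose carrier has diameter less than $10\cdot2^{-k}$. Chains are taken with respect to the whole family $L$.

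Suppose first that $k=i$. If $au$ is shorter than $u$, then $au\in W_k$ and $n(au)<n(u)$, so all stitches of $L_k$ belonging to $u$ are in $L^a$. Otherwise $n(au)=n(u)+1$, and $au\in W_k$ unless $n(u)=N$. In either event, the stitches of $L_k\sm L^a$ belonging to $u$ are those with $v\in Z_{n(u)+1}\sm Z_{n(u)}$. Follow a simple path from $v$ as in (P3), and stop just before its first vertex in $Z_{n(u)}$. The stitch of that vertex is not in $L$, so (H1) shows that we have a chain.

Suppose next that $k>i$. If $au\in W_k$, then $n(au)=n(u)$, and again all stitches of $L_k$ belonging to $u$ are in $L^a$. If $au\notin W_k$, none of them is. In this case $au$ is longer than $u$ and $a\bar u\notin W_{k-1}^+$. Since $i\le k-1$, it follows that $\bar u\notin W_{k-1}$. By (H2), the entry caps belonging to $u$ meet no other handlebody. Follow a simple path from $v$ as in (P2), stopping just before the first vertex of $Z_{n(u)}$ if there is one. Again we have a chain.

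In both cases (H4) gives the bound on the diameter, and the claim is proved.

Carriers which belong to different pairs $(k,u)$ are disjoint, and those of stage $k$ lie in $\Int B_k\sm B_{k-2}$. Apply Lemma~\ref{unravel} to each pair separately, with $F$ the inclusion into $\R^4$. Use disjoint neighborhoods which are locally finite in $\Int B$ and miss $B_{i-2}$. The resulting homeomorphisms combine to a bijection
\[
h^a:C\to C^a=c_{L^a}^{-1}(B),
\]
which is the identity on $\Sigma$ and a homeomorphism over $\Int B$. On the supports of stage $k$ it changes the image in $B$ by at most $1280\cdot2^{-k}$. So it is continuous at $\Sigma$, and hence is a homeomorphism.

By \eqref{fixold} and the definition of the stitches, $g_i$ carries the tori, gluing maps and collapses of $L^{a_i}$ onto those of $L^{a_i^{-1}}$. It therefore lifts to a homeomorphism $\tilde g_i:C^{a_i}\to C^{a_i^{-1}}$. Put
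\[
\hat g_i=\bigl(h^{a_i^{-1}}\bigr)^{-1}\circ\tilde g_i\circ h^{a_i}.\qedhere
\]
\end{proof}

Let $\cG$ be the group of homeomorphisms of the pair $(C,\Sigma)$, with the uniform topology. It is a completely metrizable topological group. Let $\res:\cG\to\Homeo(\Sigma)$ be the restriction map. We will use that $\Homeo(\Sigma)$ is locally path connected \cite{EK71} and that its orientation preserving subgroup is connected \cite{Kn26}.

\begin{lem}\label{open}
If $\cU$ is a neighborhood of $g\in\cG$, then $\ol{\res(\cU)}$ is a neighborhood of $\res(g)$. Moreover, $\res(\cG)$ is dense in $\Homeo(\Sigma)$.
\end{lem}

\begin{proof}
We may assume that $g$ is the identity. There are $j$ and $\delta>0$ such that $\cU$ contains every $h\in\cG$ which is the identity on $c^{-1}(B_j)$ and satisfies $|c\circ h-c|<\delta$. For otherwise compactness would give two distinct points of $C$ with the same image in $\Sigma$ under $c$.

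Every homeomorphism of $\Sigma$ close enough to the identity is the end $\vp^1$ of an isotopy $\vp$ which starts at the identity and has $\|\vp\|<\delta/3$. Take a subsequence of $(\vp_i)$ converging to $\vp$. By \eqref{gsize} and Lemma~\ref{lift}, along this subsequence $\hat g_i$ eventually lies in $\cU$, and $\res(\hat g_i)\to\vp^1$. This proves the first statement.

In particular, $\ol{\res(\cG)}$ is an open subgroup. So it contains all orientation preserving homeomorphisms. It also contains $\res(\hat g_1)$, which reverses orientation.
\end{proof}

\begin{thm}\label{cube}
Every homeomorphism of $\Sigma$ extends to a homeomorphism of $C$.
\end{thm}

\begin{proof}
Let $\phi\in\Homeo(\Sigma)$, and fix a complete metric on $\cG$. We construct non-empty open sets $\cU_n,\cV_n\subset\cG$ and points $y_n\in\cV_n$ such that
\begin{equation}\label{bf}
\phi\circ\res(y_n)\in\ol{\res(\cU_n)}.
\end{equation}
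By Lemma~\ref{open} we may start with $\cU_0=\cV_0=\cG$ and $y_0=\mathrm{id}$.

Given the $n$-th step, choose an open neighborhood $\cV_{n+1}$ of $y_n$, of diameter less than $2^{-n}$, with closure in $\cV_n$. The set $\phi\circ\ol{\res(\cV_{n+1})}$ is a neighborhood of $\phi\circ\res(y_n)$. By \eqref{bf} it contains $\res(x)$ for some $x\in\cU_n$. Choose an open neighborhood $\cU_{n+1}$ of $x$, of diameter less than $2^{-n}$, with closure in $\cU_n$. Then $\ol{\res(\cU_{n+1})}$ is a neighborhood of $\res(x)$, so it contains $\phi\circ\res(y_{n+1})$ for some $y_{n+1}\in\cV_{n+1}$.

The sets $\cU_n$ and $\cV_n$ shrink to points $x_\infty$ and $y_\infty$ of $\cG$. By \eqref{bf} and the continuity of $\res$, we have $\phi=\res(x_\infty y_\infty^{-1})$.
\end{proof}

\begin{thm}\label{main}
There is a $2$-sphere $\Sigma\subset\R^3$ which is not locally flat at any point, and such that every homeomorphism of $\Sigma$ onto itself extends to a homeomorphism of $\R^3$.
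\end{thm}

\begin{proof}
Extend a homeomorphism of $\Sigma$ over $C$ by Theorem~\ref{cube}, and radially over $\Rs\sm\Int B$. The extension fixes $\infty$, and $X\sm\{\infty\}$ is homeomorphic to $\R^3$ by Theorem~\ref{sphere}. By Theorem~\ref{wild}, $\Sigma$ fails to be locally flat at some point. Since all its homeomorphisms extend, it fails to be so at every point.
\end{proof}

Recall that a \emph{crumpled cube} is the closure of a complementary domain of a $2$-sphere in $\Sph^3$. Daverman and Eaton \cite{DE69} proved that any two crumpled cubes can be glued along some homeomorphism of their boundaries so as to give $\Sph^3$. If one of the two is $C$, then by Theorem~\ref{cube} the result does not depend on the gluing homeomorphism. In particular the double of $C$ is a $3$-sphere. We therefore have the following two-sided version of Theorem~\ref{main}.

\begin{thm}
Every gluing of $C$ to a crumpled cube along their boundaries yields $\Sph^3$. There is an involution of $\Sph^3$ whose fixed point set is a $2$-sphere which is wild from both sides at every point, and all of whose homeomorphisms extend to $\Sph^3$.
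\end{thm}

\begin{thebibliography}{BC71}

\bibitem[Bi52]{Bi52} R.~H.~Bing, \emph{A homeomorphism between the $3$-sphere and the sum of two solid horned spheres}, Ann. of Math. (2) \textbf{56} (1952), 354--362.

\bibitem[Bi61]{Bi61} R.~H.~Bing, \emph{A wild surface each of whose arcs is tame}, Duke Math. J. \textbf{28} (1961), 1--15.

\bibitem[Bo67]{Bo67} H.~G.~Bothe, \emph{Ein homogen wilder Knoten}, Fund. Math. \textbf{60} (1967), 271--283.

\bibitem[Bu75]{Bu75} C.~E.~Burgess, \emph{Embeddings of surfaces in Euclidean three-space}, Bull. Amer. Math. Soc. \textbf{81} (1975), 795--818.

\bibitem[Bu77]{Bu77} C.~E.~Burgess, \emph{Spheres in $E^3$ which are homogeneous over a $0$-dimensional set}, Proc. Amer. Math. Soc. \textbf{63} (1977), 171--174.

\bibitem[BC71]{BC71} C.~E.~Burgess and J.~W.~Cannon, \emph{Embeddings of surfaces in $E^3$}, Rocky Mountain J. Math. \textbf{1} (1971), 259--344.

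\bibitem[CR16]{CR16} A.~Clay and D.~Rolfsen, \emph{Ordered groups and topology}, Grad. Stud. Math., vol.~176, Amer. Math. Soc., 2016.

\bibitem[Da78]{Da78} R.~J.~Daverman, \emph{Embeddings of $(n-1)$-spheres in Euclidean $n$-space}, Bull. Amer. Math. Soc. \textbf{84} (1978), 377--405.

\bibitem[Da79]{Da79} R.~J.~Daverman, \emph{Embedding phenomena based upon decomposition theory: wild Cantor sets satisfying strong homogeneity properties}, Proc. Amer. Math. Soc. \textbf{75} (1979), 177--182.

\bibitem[DE69]{DE69} R.~J.~Daverman and W.~T.~Eaton, \emph{A dense set of sewings of two crumpled cubes yields $S^3$}, Fund. Math. \textbf{65} (1969), 51--60.

\bibitem[EK71]{EK71} R.~D.~Edwards and R.~C.~Kirby, \emph{Deformations of spaces of imbeddings}, Ann. of Math. (2) \textbf{93} (1971), 63--88.

\bibitem[FA48]{FA48} R.~H.~Fox and E.~Artin, \emph{Some wild cells and spheres in three-dimensional space}, Ann. of Math. (2) \textbf{49} (1948), 979--990.

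\bibitem[Ga79]{Ga79} G.~G.~Garza, \emph{Homogeneity by isotopy}, Proc. Amer. Math. Soc. \textbf{74} (1979), 379--380.

\bibitem[Ha00]{Ha00} K.~Habiro, \emph{Claspers and finite type invariants of links}, Geom. Topol. \textbf{4} (2000), 1--83.

\bibitem[He76]{He76} J.~Hempel, \emph{$3$-Manifolds}, Ann. of Math. Studies, vol.~86, Princeton Univ. Press, 1976.

\bibitem[Kn26]{Kn26} H.~Kneser, \emph{Die Deformationss\"atze der einfach zusammenh\"angenden Fl\"achen}, Math. Z. \textbf{25} (1926), 362--372.

\bibitem[Mi54]{Mi54} J.~Milnor, \emph{Link groups}, Ann. of Math. (2) \textbf{59} (1954), 177--195.

\bibitem[Mo77]{Mo77} E.~E.~Moise, \emph{Geometric topology in dimensions $2$ and $3$}, Grad. Texts in Math., vol.~47, Springer, 1977.

\bibitem[Mu60]{Mu60} J.~Munkres, \emph{Obstructions to the smoothing of piecewise-differentiable homeomorphisms}, Ann. of Math. (2) \textbf{72} (1960), 521--554.

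\bibitem[Pe50]{Pe50} B.~J.~Pettis, \emph{On continuity and openness of homomorphisms in topological groups}, Ann. of Math. (2) \textbf{52} (1950), 293--308.

\bibitem[Sh74]{Sh74} A.~C.~Shilepsky, \emph{Homogeneity and extension properties of embeddings of $S^1$ in $E^3$}, Trans. Amer. Math. Soc. \textbf{195} (1974), 265--276.

\end{thebibliography}

\end{document}
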